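# Poisson processes in every dimension are roughly isometric, with the optimal multiplicative constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Szegedy and Benjamini asked whether two independent Bernoulli subsets of $\mathbb Z^d$, or two independent Poisson processes in $\mathbb R^d$, are almost surely roughly isometric. Basu and Sly proved this for $d=1$, with large constants. We prove it for every $d$ and determine the infimum of the possible multiplicative constants. For intensities $\lambda_1\ge\lambda_2$ it is $(\lambda_1/\lambda_2)^{1/d}$. In particular, equal intensities allow the constant $1+\varepsilon$ for every $\varepsilon>0$, which is new even on the line.

## 1. Introduction

A map $T:S\to S'$ between subsets of Euclidean space is an *$(M,C)$-rough isometry* if every point of $S'$ is within distance $C$ of $T(S)$ and
$$M^{-1}|a-b|-C\le |Ta-Tb|\le M|a-b|+C\qquad(a,b\in S).$$

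In 2003 Abért asked whether independent infinite percolation clusters on a Cayley graph are roughly isometric. Szegedy then proposed the problem for two site percolations on $\mathbb Z^2$, disregarding connectivity, and Benjamini raised it independently for $\mathbb Z^d$. See Peled [11] for this history.

### Previous results

* For $d=1$, Peled [11] showed that constants of order $\sqrt{\log n}$ suffice for the first $n$ points. Basu and Sly [6] settled the case $d=1$, with large constants.
* For $d=2$, Basu, Sidoravicius and Sly [4] proved that measurable sets can be shrunk by bi-Lipschitz maps. They intended this as the base case of a planar rough isometry theorem, which they announced there in 2014. To my knowledge that proof has not appeared.
* The same authors [5] proved that one Bernoulli field on $\mathbb Z^2$ has a colour-preserving Lipschitz injection into another, and noted that their argument extends to $d>2$. This is cited in [10] as the higher-dimensional version of [6]. Such an injection places no constraint on the unused sites, however, so it does not give a rough isometry.
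* On a product of two regular trees the answer is negative, by Li, Yu and Zheng [10].

### New results

**Theorem 1.** Let $d\ge1$, let $\mu$ be a probability measure of full support on a finite set $\mathcal A$ of colours, and let $0<\varepsilon<1$. There are $C<\infty$ and a set $\mathcal G\subset\mathcal A^{\mathbb Z^d}$ of full product measure with the following property. For all $x,y\in\mathcal G$ there is a homeomorphism $G$ of $\mathbb R^d$ such that

* $G-\mathrm{id}$ is $\varepsilon$-Lipschitz;
* for every colour $c$, the sets $G(x^{-1}(c))$ and $y^{-1}(c)$ are within Hausdorff distance $C$.

**Theorem 2.** Let $\Pi_1,\Pi_2$ be independent Poisson processes in $\mathbb R^d$ with intensities $\lambda_1\ge\lambda_2>0$. Put $M_*=(\lambda_1/\lambda_2)^{1/d}$.

(a) If $M>M_*$, there is a deterministic $C$ such that an $(M,C)$-rough isometry $\Pi_1\to\Pi_2$ exists almost surely.

(b) If $M<M_*$ or $M=1$, then almost surely none exists for any $C$.

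The same holds for Bernoulli subsets of $\mathbb Z^d$ with densities $p_i\in(0,1)$, taking $\lambda_i=-\ln(1-p_i)$.

The borderline case $M=M_*>1$ is not decided here. Nor is Abért's original question about clusters with their graph metric.

### Method

We use the key idea of Basu, Sidoravicius and Sly's proof of clairvoyant scheduling [3], which goes back to [6]. For a block of one sample, consider the conditional probability that it can be matched to a random partner. Control the lower tail of this probability with exponents $m_j\downarrow m$. At each level, recover the losses by trying many positions for the bad sub-blocks. The idea of starting such an induction by shrinking holes comes from [4].

In [3] the exponent is $m=60000$. A map close to an isometry shrinks holes only slightly, so we need an induction that works for every $m>1$. We therefore let each cluster of defects move over almost the whole next scale. The resulting gain nearly equals the entropy of the cluster's position, and any $m>1$ tips the balance. The cost recursion (1) below is of Derrida–Retaux type [8].

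## 2. Shrinking holes

Until Section 6, distances are in the sup norm and logarithms are to base 2. Cubes are half-open, and $|D|$ denotes volume. We assume $|\mathcal A|\ge2$ and $\varepsilon\le1/8$, and prove Theorem 1 with $4\varepsilon$ in place of $\varepsilon$.

An *$\varepsilon$-deformation of $V$* is a map $\varphi:\mathbb R^d\to\mathbb R^d$ such that $\varphi-\mathrm{id}$ is $\varepsilon$-Lipschitz and vanishes off $V$. It is a 2-bi-Lipschitz homeomorphism preserving $V$, and its inverse is a $2\varepsilon$-deformation. Deformations of disjoint sets glue to a deformation of the union with the same constant. To see this, split a segment at a point where it leaves one of the sets.

A *cell* is a unit cube of the grid $\mathbb Z^d$. A *pattern* assigns a nonempty set $A_e\subset\mathcal A$ to each cell $e$ of some region. The cell is *deficient* if $A_e\ne\mathcal A$. Let $f$ be the function equal to $-\log\mu(A_e)$ on $e$. Its nonzero values lie in a fixed interval $[f_-,f_+]\subset(0,\infty)$.

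A cube made of cells is *dense* if the fraction of its cells that are deficient exceeds $2^{-d-1}$. It is *compressible* if it is dense and this fraction is at most $1/2$.

**Lemma 3.** There is $\kappa=\kappa(d,\mu,\varepsilon)\in(0,1)$ such that every compressible cube $D$ has an $\varepsilon$-deformation $\varphi$ with
$$\sum_{e\subset D}f(e)\,|\varphi(e)|\le(1-\kappa)\int_Df .$$

*Proof.* Rescale $D$ to the unit cube. We use two standard theorems, whose constants depend only on $d$.

* Bogovskii [7]: if $g\in L^2(D)$ has mean zero, there is a vector field $v\in H^1_0(D)^d$ with $\operatorname{div}v=g$ and $\|\nabla v\|_2\le C\|g\|_2$.
* Lipschitz truncation [1, 9]: for $v\in H_0^1(D)^d$ and $t>0$, there is a $Ct$-Lipschitz field $v_t$, vanishing off $D$, with $|\{v_t\ne v\}|\le Ct^{-2}\|\nabla v\|_2^2$.

Take $g=f-\int f$. Then
$$\int f\operatorname{div}v=\operatorname{Var}f\ge \beta:=2^{-d-2}f_-^2 .$$
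The gradients of $v$ and $v_t$ agree almost everywhere on $\{v=v_t\}$. By Cauchy–Schwarz, $\int f\,|\operatorname{div}v_t-\operatorname{div}v|=O(1/t)$. Fix $t$, independently of the pattern, so that this is at most $\beta/2$.

For $\varphi=\mathrm{id}-\zeta v_t$ with $\zeta$ small, the sum in the lemma becomes
$$\int f\det(I-\zeta\nabla v_t)\le\int f-\zeta\beta/2+O(\zeta^2).$$
Fix $\zeta$ small enough, and use $\int f\le f_+$. ∎

**Choice of constants.** Fix $1<m<m_*<2$ with $m_*(1-\kappa/2)<1$. Next fix a large integer $n_0$, and finally a large integer $K$. Implicit constants never depend on $n_0$, on $K$, or on the level $j$ introduced below. Inequalities between explicit functions of $n\ge n_0$ hold because $n_0$ is large.

Rescale so that the coloured sites form the lattice $K^{-1}\mathbb Z^d$. The pattern of a colouring records the colours present in each cell. Write $X$ for an i.i.d. colouring with law $\mu$. Given a pattern, put
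$$w(D)=(1-\kappa/2)K^d\int_Df,\qquad w(\mathcal D)=\sum_{D\in\mathcal D}w(D).$$

**Lemma 4.** For $K$ large, the following hold for all cubes $D$ made of cells.

(a) Fix a pattern for which $D$ is compressible. With probability at least $2^{-w(D)}$, there is an $\varepsilon$-deformation $\varphi$ of $D$ such that, for every cell $e\subset D$, the set of colours of $X$ in $\varphi(e)$ is $A_e$.

(b) For the pattern of $X$, we have $\mathbb E[2^{m_*w(D)};\,D\text{ dense}]\le2^{-2n_0^5|D|}$.

*Proof.* (a) Take $\varphi$ from Lemma 3. Since $\varphi$ is 2-bi-Lipschitz, $\varphi(e)$ contains $\nu_e=K^d(|\varphi(e)|+O(1/K))\ge|\mathcal A|$ sites. Its set of colours equals $A_e$ with probability at least $(\min\mu)^{|\mathcal A|}\mu(A_e)^{\nu_e}$. These events are independent, so minus the logarithm of their joint probability is at most
$$(1-\kappa)K^d\int_Df+O(K^{d-1}|D|).$$
This is at most $w(D)$, because $\int_Df\ge2^{-d-1}f_-|D|$.

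(b) There are at most $2^{|\mathcal A||D|}$ patterns on $D$, and each has probability at most $2^{-K^d\int_Df}$. Use $m_*(1-\kappa/2)<1$ and the same lower bound on $\int_Df$. ∎

## 3. The hierarchy

Put $\ell_0=1$. At level $j\ge0$ write $n=n_0+j$ and
$$\ell=\ell_j,\qquad L=\ell_{j+1}=2^{n^4}\ell,\qquad r=2^{-n}L,\qquad s=2^{-n^2}r,$$
$$N=(L/\ell)^d=2^{dn^4},\qquad k=n^3,\qquad \gamma=dn^4-n^3,\qquad m_j=m+1/n\le m_*.$$
We restore the subscript $j$ when necessary. Note that $N_{j+1}=2^{O(n^3)}N$.

The cubes of the grid $\ell_j\mathbb Z^d$ are *$j$-cubes*. When passing between levels $j$ and $j+1$, we call the $(j+1)$-cubes *parents* and the cubes of the grid $s\mathbb Z^d$ *tiles*. *Dyadic cubes* are the cubes of the grids $2^i\mathbb Z^d$, $i\ge0$.

For a union $B$ of $j$-cubes, $\#B$ is the number of its cubes, and $B^{[i]}$ is $B$ with $i$ layers of $j$-cubes added. Thus $\#B^{[i]}\le(2i+1)^d\#B$. The *components* of $B$ are obtained by joining $j$-cubes at distance at most $10\ell_j$. These notions always refer to the level of $B$.

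### Diagrams

A diagram is a finite description of a collection of defects. It has a *support* $V$ and a *cost* $W$.

A *0-diagram* consists of a nonempty finite union $V$ of cells, a pattern on $V$, and a family $\mathcal D$ of disjoint compressible cubes in $V$ covering all deficient cells. Its cost is $W=w(\mathcal D)$.

A *$(j+1)$-diagram* consists of a nonempty finite union $V$ of parents and a possibly empty family of $j$-diagrams $\Delta_i$. Their supports $V_i$ must be at distance at least $2r$ from each other and at least $3L/2$ from $V^c$. In particular there are at most $2^{dn}\#V$ of them. The cost is
$$W=\sum_i(h_i-\gamma)_+,\qquad h_i=W(\Delta_i)+\#V_i. \tag{1}$$

A $j$-diagram $\Delta$ has translates $\Delta+z$ for $z\in\ell_j\mathbb Z^d$. It is *easy* if $W=0$, $\#V\le5^dk$ and $\operatorname{diam}V\le2^n\ell$.

### Marks, fitting and answering

For a colouring $x$ we define recursively which cubes are *marked*, and when $x$ *fits* or *answers* a diagram. Informally, $x$ fits a diagram that describes its own defects, and answers one for which it supplies a partner.

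**Level 0.** The marked cells are the deficient ones. The colouring $x$ fits a 0-diagram if its pattern on $V$ is the given one. It answers the diagram if, for some $\varepsilon$-deformation $\varphi$ of $V$, the set of colours of $x$ in $\varphi(e)$ is $A_e$ for every cell $e\subset V$.

**From level $j$ to level $j+1$.** A component $B$ of the set of marked $j$-cubes is *light* if $\#B\le k$ and $x$ fits an easy diagram with support $B^{[2]}$.

A tile is *rich* if, for every easy $j$-diagram, $x$ answers all but at most $2^{1-n}(s/\ell)^d$ of its translates with support in that tile. Otherwise the tile is *poor*.

A parent is *unmarked* if all of the following hold, and *marked* otherwise:

* it contains at most $k$ marked $j$-cubes, each belonging to a light component;
* all its tiles are rich;
* it contains no dense dyadic cube with side in $[\ell,L]$.

The colouring $x$ *fits* the $(j+1)$-diagram $(V,(\Delta_i))$ if:

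* **(F1)** it fits every $\Delta_i$;
* **(F2)** every marked $j$-cube in $V\setminus\bigcup V_i$ has an unmarked parent and is at distance at least $2r$ from $\bigcup V_i$;
* **(F3)** every marked parent in $V$ is at distance at least $L$ from $V^c$.

It *answers* the diagram if there are $z_i\in\ell\mathbb Z^d\cap[0,s)^d$ such that:

* **(A1)** it answers every $\Delta_i+z_i$;
* **(A2)** every marked $j$-cube in $V$ lies in $\bigcup(V_i+z_i)$;
* **(A3)** every poor tile in $V$ is within distance $3s$ of $\bigcup V_i$.

By induction these definitions are local. Whether a $j$-cube $q$ is marked depends only on $x$ in $q^{[1]}$. Fitting and answering depend only on $x$ in $V^{[1]}$. Richness depends only on the tile and one surrounding layer of $j$-cubes. For the inductive step, note that one can decide whether a cube belongs to a light component by looking within distance $O(k\ell)<L$. Marks, fitting and answering at level $j$ are covariant under $\ell_j\mathbb Z^d$.

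### The diagram of a region

A *$j$-region* is a pair $(B,\mathcal D)$, where $B$ is a nonempty finite union of $j$-cubes and $\mathcal D$ is a family of disjoint dyadic cubes in $B$ of side at least $\ell_j$. It is *admissible* for $x$ if:

* no $j$-cube in $B^{[2]}\setminus B$ is marked;
* every cube in $\mathcal D$ is compressible;
* $\mathcal D$ covers every dense $j$-cube in $B$.

The family $\mathcal D$ keeps large holes intact when we descend to smaller scales. Write $\mathcal D|_{B'}$ for the members of $\mathcal D$ contained in $B'$.

**Lemma 5.** To each admissible region one can assign a diagram with support $V=B^{[2]}$ that $x$ fits. Admissibility and this diagram depend only on $x$ in $B^{[3]}$. If $W(B,\mathcal D)$ denotes its cost, then
$$W(B,\mathcal D)=\sum_{B'}W(B',\mathcal D|_{B'}), \tag{2}$$
where the sum is over the components of $B$, all of which give admissible regions.

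*Proof.* At level 0, use $\mathcal D$ and the pattern of $x$.

At level $j+1$, a parent in $B$ that is not covered by $\mathcal D$ is not dense. Add to $\mathcal D$ the maximal dense dyadic subcubes, of side at least $\ell$, of all such parents. Call the result $\mathcal D'$. Each added cube is compressible, because the next larger dyadic cube is not dense. Parents in $V\setminus B$ are unmarked, so $\mathcal D'$ covers every dense $j$-cube in $V$.

Consider the $j$-cubes in $V$ that are marked or covered by $\mathcal D'$. Form clusters by joining cubes at distance at most $3r$, and let $C_i$ be the clusters that meet $B$.

Every cube $q$ of $C_i$ is within distance $L/4$ of $B$. Otherwise, take a self-avoiding path in $C_i$ from $q$ to $B$. Since $4r(3^dk+1)<L/4$, its first $3^dk+1$ cubes lie outside $B$ and in the $3^d$ parents around $q$. This is impossible, because an unmarked parent contains at most $k$ marked cubes.

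Each $(C_i,\mathcal D'|_{C_i})$ is an admissible $j$-region. Let $\Delta_i$ be its diagram. The supports $C_i^{[2]}$ are at least $2r$ apart and at least $3L/2$ from $V^c$, so we obtain a $(j+1)$-diagram.

Condition (F1) holds by induction. Any remaining marked $j$-cube of $V$ lies outside $B$ and more than $3r$ from every $C_i$, which gives (F2). All marked parents of $V$ lie in $B$, which gives (F3).

Locality is clear from the construction. The supports arising from different components of $B$ are more than $6L$ apart, so the construction runs separately on them. This proves (2). ∎

## 4. The recursive estimates

For a $j$-cube $q$ and a set $T$, let $\pi(q\mid x,T)$ be the probability that $q$ is marked for $X$, given that $X=x$ on $T$. Say that $x$ *seals* a union $V$ of $j$-cubes if
$$\pi(q\mid x,V^{[1]})\le N^{-3}\quad\text{for every $j$-cube }q\not\subset V.$$
Sealing will let us condition on a rare answer without creating marks next to it.

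Put $c_j=C_0\sum_{i<j}\ell_i^{-d}\le2C_0$, where $C_0=C_0(d)$ is chosen in Step 4 below.

**Proposition 6.** The following hold at every level $j$.

**(P)** A given $j$-cube is marked with probability at most $N^{-6}$.

**(A)** For every $j$-diagram $\Delta$ with support $V$,
$$\mathbb P(X\text{ answers }\Delta\text{ and seals }V)\ge2^{-W(\Delta)-4^{-n}\#V}.$$

**(T1)** For every fixed $j$-region $(B,\mathcal D)$, with $\Phi=\bigcup\mathcal D$,
$$\mathbb E\big[2^{m_j(W(B,\mathcal D)-w(\mathcal D))};\text{ admissible}\ \big|\ X|_\Phi\big]\le2^{\#B^{[2]}+c_j|\Phi|}.$$

**(T2)** If $\#B\le k$, then
$$\mathbb E\big[2^{m_jW(B,\emptyset)};\text{ admissible},\ W(B,\emptyset)>0\big]\le N^{-8}.$$

*Proof.* At level 0, (P) follows from Lemma 4(b). For (A), apply Lemma 4(a) in each cube of $\mathcal D$, and require every other cell of $V^{[1]}$ to contain all colours. The probability is at least $2^{-W}(1-N^{-6})^{3^d\#V}$. Both (T1) and (T2) are trivial, since $W=w(\mathcal D)$.

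Assume all four statements at level $j$. We will use two elementary facts.

* If $D$ has side at least $\ell$, then $n_0^5|D|\ge n^5$.
* Given a finite set $S$ of $j$-cubes, there are at most $C(d)^t$ sets of $t$ cubes that contain $S$ and all of whose components meet $S$. To see this, explore outwards from $S$ in a graph of bounded degree.

**Step 1: a tile is poor with probability at most $N^{-8}$.**

Define the size of a diagram to be $\#V$ plus the sizes of its subdiagrams $\Delta_i$. A $j$-diagram has size at most $2^{dn^2}(W+\#V)$. This follows by induction from
$$\sum_ih_i\le W+\gamma2^{dn}\#V .$$
So an easy diagram has size $2^{O(n^2)}$. Up to translation, each cube in it is specified by $O(n^5)$ bits, including its colour set at level 0. Hence there are at most $\exp(2^{O(n^2)})$ easy diagrams up to translation.

By (A), a given translate of an easy diagram is unanswered with probability at most $2^{-n}$. Divide the translates supported in the tile into residue classes modulo $2^{n+1}\ell$. Within a class the events are independent, and there are at most
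$$\nu=\big(s/(2^{n+1}\ell)\big)^d=2^{dn^4-O(n^2)}$$
of them. If the tile is poor, some class of some easy diagram has more than $2^{1-n}\nu$ failures. By Hoeffding's inequality, a given class does so with probability at most $\exp(-2\cdot4^{-n}\nu)$. A union bound completes the step.

**Step 2: (P) at level $j+1$.**

If a parent $Q$ is marked, one of the following occurs.

1. $Q$ contains a poor tile.
2. $Q^{[1]}$ contains a dense dyadic cube with side in $[\ell,L]$.
3. $Q^{[1]}$ contains more than $k$ marked $j$-cubes.
4. Some connected set $B$ of at most $k$ $j$-cubes meets $Q$, the region $(B,\emptyset)$ is admissible, and $W(B,\emptyset)>0$.

Indeed, suppose the first three fail. Then a component meeting $Q$ is not light, although it has at most $k$ cubes and none of them is dense. By Lemma 5 its cost must be positive.

In case 3, at least $k/3^d$ of the marked cubes have disjoint neighbourhoods $q^{[1]}$. Thus Step 1, Lemma 4(b), (P) and (T2) bound the total probability by
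$$N^{-7}+O(N)2^{-n^5}+(3^dN^{-5})^{k/3^d}+2^{O(n^3)}N^{-7}\le N_{j+1}^{-6}.$$

**Step 3: (A) at level $j+1$.**

Let $\Delta=(V,(\Delta_i))$ and put $\theta=N^{-3}$. For each $i$ we choose a set of shifts $Z_i\subset\ell\mathbb Z^d\cap[0,s)^d$ such that the sets $V_i^{[2]}+z$, $z\in Z_i$, are disjoint. If $\#V_i\ge2\gamma$, take $Z_i=\{0\}$. Otherwise a greedy choice gives
$$N\ge|Z_i|\ge\frac{(s/\ell)^d}{(2\cdot5^d\gamma)^2}\ge2^{\gamma+n}.$$

For $z\in Z_i$ define two events, both determined by $X$ on $V_i^{[1]}+z$:

* $A_z$: $X$ answers $\Delta_i+z$ and seals $V_i+z$;
* $S_z$: $\pi(q\mid X,V_i^{[1]}+z)\le\theta$ for every $j$-cube $q$.

Let $E_i$ be the event that $A_z$ holds for some $z\in Z_i$, and $S_{z'}$ holds for all other $z'\in Z_i$. We claim that
$$\mathbb P(E_i)\ge(1-2/N)\,2^{-(h_i-\gamma)_+}. \tag{3}$$

If $\#V_i\ge2\gamma$, this follows directly from (A). Otherwise, $\mathbb P(A_z)\ge2^{-h_i}$. Independence and the concavity of $t\mapsto1-e^{-2^nt}$ give
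$$\mathbb P\Big(\bigcup_zA_z\Big)\ge1-\exp(-2^{\gamma+n-h_i})\ge(1-e^{-2^n})\,2^{-(h_i-\gamma)_+}.$$
By (P) and Markov's inequality, $\mathbb P(S_z^c)\le2\cdot5^d\gamma\theta$. Therefore
$$\mathbb P\Big(\bigcup_zA_z\setminus E_i\Big)\le\sum_{z'}\mathbb P(S_{z'}^c)\,\mathbb P\Big(\bigcup_{z\ne z'}A_z\Big)\le\frac1N\,\mathbb P\Big(\bigcup_zA_z\Big).$$
This proves (3).

The events $E_i$ are independent and are determined by $X$ on $T=\bigcup_i\bigcup_{z\in Z_i}(V_i^{[1]}+z)$. Condition on a value of $X|_T$ for which they all hold, and choose witnessing shifts $z_i$. It remains to avoid the following events.

1. A given $j$-cube $q$ in $V\setminus\bigcup(V_i+z_i)$ is marked.
2. A given tile in $V$, more than $3s$ from $\bigcup V_i$, is poor.
3. A given parent $Q$ in $V^{[2]}\setminus V$ has $\pi(Q\mid X,V^{[1]})>N_{j+1}^{-3}$.

Each has conditional probability at most $\theta$. For type 1, $q^{[1]}$ meets at most one of the sets making up $T$, so we can use sealing, $S_z$ or (P). Events of types 2 and 3 do not depend on $X|_T$; for type 3 this uses $\operatorname{dist}(V_i,V^c)\ge3L/2$. Type 2 is bounded by Step 1, and type 3 by Step 2 and Markov's inequality.

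We use the Lovász local lemma [2, Lemma 5.1.1] in this form. Suppose $t$ events each have probability at most $\theta$, and each is independent of the family of all but at most $1/(4\theta)$ of the others. Then none occurs with probability at least $(1-2\theta)^t$.

Our conditional law is a product measure. Each event is attached to a parent $Q\subset V^{[2]}$ and depends only on $Q^{[1]}$, and there are at most $3N$ events per parent. So the dependency degree is at most $3\cdot5^dN$, and the lemma applies. Together with (3), the probability in (A) is at least
$$2^{-W(\Delta)}(1-2/N)^{2^{dn}\#V}(1-2\theta)^{3\cdot5^dN\#V}\ge2^{-W(\Delta)-4^{-n-1}\#V}.$$

**Step 4: (T1) and (T2) at level $j+1$.**

Fix a $(j+1)$-region $(B,\mathcal D)$. Put $V=B^{[2]}$ and $m'=m_{j+1}$. When the region is admissible, use the notation of Lemma 5 and set
$$\mathcal N=\mathcal D'\setminus\mathcal D,\qquad\Phi'=\bigcup\mathcal D',\qquad U=\bigcup_iC_i,\qquad H=\sum_ih_i .$$
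By (1) and (2),
$$W(B,\mathcal D)\le(H-\gamma)_+,\qquad H=\sum_{J}\big(W(J,\mathcal D'|_J)+\#J^{[2]}\big), \tag{4}$$
where $J$ runs over the level-$j$ components of $U$.

We estimate the conditional expectation of $2^{m'(H-w(\mathcal D))}$ by summing over the possible values of $(\mathcal N,U)$. If a given value occurs, then every cube in $\mathcal N$ is dense, and each component $J$ satisfies the event
$$R_J=\{(J,\mathcal D'|_J)\text{ is admissible and all $j$-cubes of }J\setminus\Phi'\text{ are marked}\}.$$
The sets $J^{[3]}$ are disjoint. So after conditioning on $X|_{\Phi'}$, the contributions of the components factorise into
$$\alpha(J)=\mathbb E\big[2^{m'(W(J,\mathcal D'|_J)-w(\mathcal D'|_J)+\#J^{[2]})};\,R_J\ \big|\ X|_{\Phi'}\big].$$

Regard $\Phi'$ as a union of $j$-cubes. Any $t$ cubes outside $(\Phi')^{[1]}$ are all marked with conditional probability at most $N^{-6t/3^d}$. Also $1-m'/m_j\ge1/(4n^2)$. Hölder's inequality and (T1) therefore give
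$$\alpha(J)\le2^{3\cdot5^d\#J+c_j|\Phi'\cap J|}\ \tau^{\#(J\setminus(\Phi')^{[1]})},\qquad\tau=2^{-n^2/3^d}. \tag{5}$$
There are four kinds of factor.

*(i) Components meeting $\Phi'$.* Suppose $\Phi'$ consists of $b\ge1$ $j$-cubes. Sum the product of the bounds (5) over all possible unions of these components. For constants $C_1,C_0$ depending only on $d$, the result is at most
$$2^{c_j|\Phi'|}\sum_tC_1^t\,\tau^{(t-3^db)_+}\le2^{c_j|\Phi'|+C_0b}=2^{c_{j+1}|\Phi'|}.$$
This fixes $C_0$. If $b=0$, the factor is 1.

*(ii) New cubes.* Now integrate over the disjoint cubes $D\in\mathcal N$, giving each its share of the bound in (i). By Lemma 4(b), each contributes
$$2^{c_{j+1}|D|}\,\mathbb E[2^{m'w(D)};D\text{ dense}]\le2^{-n^5}\le N^{-8}.$$
There are at most $2N\#V$ candidates for $D$.

*(iii) Components disjoint from $\Phi'$ with $\#J>k$.* For components disjoint from $\Phi'$, the conditioning has no effect. By (5), the sum of $\alpha(J)$ over large components containing a given cube is at most $\sum_{t>k}(C_1\tau)^t\le N^{-8}$.

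*(iv) Components disjoint from $\Phi'$ with $\#J\le k$.* Split $\alpha(J)=\alpha_0(J)+\alpha_1(J)$ according to whether $W(J,\emptyset)$ is zero or positive. By (P) and (T2),
$$\alpha_0(J)\le2^{O(n^3)}N^{-6},\qquad\alpha_1(J)\le2^{O(n^3)}N^{-8}.$$
There are at most $2^{O(n^3)}N\#V$ candidates for $J$.

Let $\sigma_0$ be the sum of all the $\alpha_0(J)$. Let $\sigma_1$ be the sum of all the factors in (ii) and (iii) and all the $\alpha_1(J)$. Then
$$\sigma_0\le2^{O(n^3)}N^{-5}\#V,\qquad\sigma_1\le2^{O(n^3)}N^{-7}\#V.$$
Dropping the compatibility conditions between the factors gives
$$\mathbb E\big[2^{m'(H-w(\mathcal D))};\text{ admissible}\ \big|\ X|_\Phi\big]\le2^{c_{j+1}|\Phi|}e^{\sigma_0+\sigma_1}.$$
Since $W\le H$, this proves (T1).

For (T2), let $\mathcal D=\emptyset$ and $\#B\le(n+1)^3$, so that $e^{\sigma_0+\sigma_1}\le2$. The terms of the expansion containing a factor counted in $\sigma_1$ sum to at most $2\sigma_1$. In every other term, $H=\sum_J\#J^{[2]}$. Those with $H>\gamma$ sum to at most
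$$2^{-9\gamma}\exp\Big(\sum_J2^{9\#J^{[2]}}\alpha_0(J)\Big)\le2^{1-9\gamma}\le N^{-8}.$$
By (4),
$$\mathbb E[2^{m'W};\text{ admissible},\,W>0]\le2^{-m\gamma}(2\sigma_1+N^{-8})\le2^{O(n^3)}N^{-7-m}\le N_{j+1}^{-8}.$$
The last inequality is where $m>1$ is used. ∎

## 5. Construction of the map

Fix two colourings $x,y$, and put $\eta_j=32s/r=2^{5-n^2}\le\varepsilon$.

A *$j$-scheme* consists of an $\eta_j$-Lipschitz map $u:\mathbb R^d\to\mathbb R^d$ and a family of *pieces* $(\Delta,z)$, where $\Delta$ is a $j$-diagram and $z\in\ell_j\mathbb Z^d$. We require:

* **(S1)** the supports $V$ are disjoint, and $u=z$ on $V$;
* **(S2)** for each piece, either $x$ fits $\Delta$ and $y$ answers $\Delta+z$, or $x$ answers $\Delta$ and $y$ fits $\Delta+z$;
* **(S3)** the sets $V$ cover the $x$-marked $j$-cubes, and the sets $V+z$ cover the $y$-marked ones.

The map $F=\mathrm{id}+u$ is a 2-bi-Lipschitz homeomorphism with $F(V)=V+z$. The scheme is *rooted* if $u(0)=0$ and all supports are at distance at least $\ell_j$ from $0$.

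**Lemma 7.** Every $(j+1)$-scheme, with map $u$, gives rise to a $j$-scheme whose map $u'$ satisfies $\|u'-u\|_\infty\le2s$. Each of its supports lies in an old support or has diameter at most $s$. If the old scheme is rooted and neither colouring has a marked $j$-cube within distance $L$ of $0$, the new scheme can be taken rooted.

*Proof.* **Inherited pieces.** Let $(\Delta,z)$ be an old piece, with subdiagrams $\Delta_i$ and answering shifts $z_i$. If $x$ fits and $y$ answers, replace it by the pieces $(\Delta_i,z+z_i)$. In the other case, replace it by the pieces $(\Delta_i+z_i,z-z_i)$.

These pieces satisfy (S2). Their supports lie in the old supports and are at least $r$ apart. On each support, the shift differs from $u$ by at most $s$.

**Loose cubes.** Call a marked $j$-cube of either colouring *loose* if the inherited pieces do not cover it in the sense of (S3). A loose cube $q$ of $x$ has three properties.

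1. Its parent is unmarked for $x$.
2. It is at distance at least $r$ from all inherited supports.
3. $F(q)$ is at distance at least $r/2$ from every poor tile of $y$.

If $q$ lies outside all old supports, properties 1 and 2 follow from (S3) and the definition of a diagram. If it lies in an old support, then by (A2) it is $x$ that fits the diagram, and (F2) applies.

For property 3, a poor tile $P$ of $y$ has a marked parent, so $P\subset V+z$ for some old piece. If $x$ answers and $y$ fits, then $q$ lies outside $V$, and (F3) gives $\operatorname{dist}(q,P-z)\ge L$. In the other case, (A3) puts $P-z$ within $3s$ of some $V_i$, while $\operatorname{dist}(q,V_i)\ge2r$. Either way $\operatorname{dist}(q,P-z)\ge r$. Since $F(P-z)=P$, property 3 follows.

The same argument gives the corresponding properties for loose cubes of $y$, using $F^{-1}$ and the shifted supports.

**Groups.** By property 1, a component of marked cubes that contains a loose cube is light. For each such component $J$, of either colouring, choose an easy diagram with support $J^{[2]}$ that the colouring fits. Choose also a point $b$ in a loose cube of $J$. The *base point* of $J$ is $b$ for a component of $x$, and $F^{-1}(b)$ for a component of $y$.

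By property 1, a set of diameter at most $L/2$ contains at most $g=2^{d+1}k$ base points, counted with multiplicity. Form groups by joining base points at distance at most $r$. Since $gr\le L/2$, every group has at most $g$ members.

For each group, fix one base point $a_0$ and consider the $(s/\ell)^d$ candidate shifts
$$z\in\ell\mathbb Z^d\cap\big(u(a_0)+[0,s)^d\big).$$
Within distance $r$ of the group's base points,
$$|u-z|\le s+\eta_{j+1}(g+1)r\le2s. \tag{6}$$
Propose the piece $(\Delta,z)$ for each chosen diagram of $x$ in the group, and $(\Delta-z,z)$ for each chosen diagram of $y$. By (6), the support of a proposed piece is within $3s$ of its base point $a$, and its shifted support is within $3s$ of $F(a)$.

**Choice of the shift.** For a given diagram, consider the translate that the other colouring must answer. Its support fails to lie in a single tile for at most a fraction $d2^n\ell/s\le2^{-n}$ of the candidates. Otherwise it lies in one of at most $2^d$ tiles, all rich by property 3. So (S2) fails for at most a fraction $(2^{d+1}+1)2^{-n}$ of the candidates.

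Proposed supports coming from the same colouring are disjoint. Two coming from different colourings overlap for at most $(5^dk)^2$ candidates. The total fraction excluded is at most
$$g(2^{d+1}+1)2^{-n}+g^2(5^dk)^2(\ell/s)^d<1.$$
Choose a remaining shift for each group and add its pieces. Now (S2) and (S3) hold.

**The new map.** By property 2 and the definition of the groups, two distinct supports are at least $r/4$ apart unless they belong to the same group. On each support put $\psi=z-u$, where $z$ is its shift. Then $|\psi|\le2s$.

The function $\psi$ is $\eta_{j+1}$-Lipschitz on each inherited support and on the union of the supports of each group. Hence it is $(16s/r)$-Lipschitz on the union of all supports. Extend each coordinate to $\mathbb R^d$ with the same constant, by McShane's formula
$$\psi_i(a)=\inf_b\big(\psi_i(b)+(16s/r)|a-b|\big),$$
and truncate it to $[-2s,2s]$. If there are no pieces, take $\psi=0$. Then $u'=u+\psi$ is $\eta_j$-Lipschitz and satisfies (S1).

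In the rooted case, all supports are at least $L/4$ from $0$. We may therefore also prescribe $\psi(0)=0$ before extending. ∎

**Lemma 8.** A 0-scheme gives a homeomorphism $G$ such that $G-\mathrm{id}$ is $4\varepsilon$-Lipschitz and, for every colour $c$, the sets $G(x^{-1}(c))$ and $y^{-1}(c)$ are within Hausdorff distance 4. Moreover $|G(0)|\le|u(0)|+2\delta$, where $\delta$ is the diameter of the support containing $0$, or zero if there is none.

*Proof.* For each piece, the answer provides an $\varepsilon$-deformation $\varphi$ of $V$, after translating back by $z$ if $y$ answers. Define $\chi$ on $V$ to be $\varphi$ if $y$ answers and $\varphi^{-1}$ if $x$ answers. Let $\chi$ be the identity elsewhere. Put $G=F\circ\chi$. The Lipschitz bound and the bound on $G(0)$ follow, because $\chi$ is a $2\varepsilon$-deformation preserving each support.

Each support is partitioned into sets $E$ such that $E$ and $G(E)$ have diameter at most 2, and $x$ has the same colours in $E$ as $y$ has in $G(E)$. These sets are the cells $e$ in the first case and the sets $\varphi(e)$ in the second.

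By (S3), cells outside the supports contain all colours of $x$, and cells outside the shifted supports contain all colours of $y$. Thus $G$ sends each site of $x$ to within distance 2 of a site of $y$ of the same colour, and $G^{-1}$ does the converse. Since $G$ is 2-Lipschitz, the lemma follows. ∎

**Proof of Theorem 1.** Let $x^{(j)}$ be the periodic extension of the restriction of $x$ to $[-2\ell_j,2\ell_j)^d$. Let $\mathcal G$ be the set of colourings $x$ such that, for all sufficiently large $j$:

* $x^{(j)}$ has no marked $j$-cube;
* $x$ has no marked $j$-cube within distance $\ell_{j+1}$ of $0$.

For a $j$-cube $q$, the restriction of $X^{(j)}$ to $q^{[1]}$ is i.i.d. So by (P), the two conditions fail at level $j$ with probability at most $(4^d+3^dN_j)N_j^{-6}$. By Borel–Cantelli, $\mathcal G$ has full measure.

Let $x,y\in\mathcal G$ satisfy these conditions for $j\ge j_0$, and take $p>j_0$. The empty family with $u=0$ is a rooted $p$-scheme for $x^{(p)},y^{(p)}$. Apply Lemma 7 repeatedly. By locality, the schemes can be kept rooted down to level $j_0$.

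At level 0 we then have $|u(0)|\le2\sum_{j<j_0}s_j$. A support containing $0$ lies in one created below level $j_0$, so it has diameter at most $\ell_{j_0}$. Lemma 8 gives maps $G_p$ with $G_p(0)$ bounded independently of $p$.

By Arzelà–Ascoli, a subsequence converges locally uniformly to a map $G$. The map $G-\mathrm{id}$ is $4\varepsilon$-Lipschitz, so $G$ is a homeomorphism. The $G_p$ are uniformly bi-Lipschitz, and $x^{(p)},y^{(p)}$ eventually agree with $x,y$ on every bounded set. Hence the Hausdorff bound passes to the limit. In the original units we obtain $C=4K$. ∎

## 6. Proof of Theorem 2

Distances are now Euclidean. The unit cells occupied by a Poisson process of intensity $\lambda$ form a Bernoulli set of density $1-e^{-\lambda}$, within bounded distance of the process. So it suffices to treat Poisson processes.

**Existence.** The processes $\lambda_i^{1/d}\Pi_i$ have unit intensity. Colour each unit cell according to whether it is occupied, and apply Theorem 1. For $\varepsilon$ small, the map
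$$a\mapsto\lambda_2^{-1/d}G(\lambda_1^{1/d}a)$$
is $M$-bi-Lipschitz. It carries $\Pi_1$ to within a deterministic Hausdorff distance of $\Pi_2$. Moving each image to a nearest point of $\Pi_2$ proves (a).

**Nonexistence for $M<M_*$.** Let $\rho_i(R)=\max_{|a|\le R}\operatorname{dist}(a,\Pi_i)$, and let $\omega_d$ be the volume of the unit ball. Almost surely,
$$\rho_i(R)\sim\Big(\frac{d\ln R}{\lambda_i\omega_d}\Big)^{1/d}. \tag{7}$$
The upper bound follows from a union bound over a unit grid, and the lower bound from a packing by disjoint balls. In both cases apply Borel–Cantelli along powers of two.

Suppose $T$ is an $(M,C)$-rough isometry, and fix $M'>M$. On a maximal $t$-separated subset of $\Pi_1$, with $t$ large, $T$ is $M'$-Lipschitz. By Kirszbraun's theorem this restriction extends to an $M'$-Lipschitz map $f:\mathbb R^d\to\mathbb R^d$. On $\Pi_1$, the map $f$ is within bounded distance of $T$. Construct $g$ in the same way from a rough inverse of $T$. Then
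$$|f(g(v))-v|=O\big(1+\operatorname{dist}(v,\Pi_2)\big).$$

For $R$ large and $|b|\le R$, the map $v\mapsto b+v-f(g(v))$ sends the ball of radius $2R$ into itself. By Brouwer's fixed point theorem, $b=f(a)$ for some $a=g(v)$ with $|a|\le3M'R$. Hence
$$\rho_2(R)\le M'\rho_1(3M'R)+O(1).$$
By (7), $M'\ge M_*$. Letting $M'\downarrow M$ gives $M\ge M_*$.

**Nonexistence for $M=1$.** Suppose $T$ is a $(1,C)$-rough isometry, and fix $a_0\in\Pi_1$. For each coordinate vector $e_i$, let $b\in\Pi_1$ tend to infinity with $b/|b|\to e_i$. Pass to a subsequence along which $Tb/|Tb|$ converges, say to $\theta_i$. Comparing $|b-a_0|-|b-a|$ with $|Tb-Ta_0|-|Tb-Ta|$ gives
$$|\langle a-a_0,e_i\rangle-\langle Ta-Ta_0,\theta_i\rangle|\le2C\qquad(a\in\Pi_1).$$
So there is an affine map $S$ with $|S(Ta)-a|$ bounded on $\Pi_1$. It is invertible, because $\Pi_1$ does not lie within bounded distance of a hyperplane. It maps $\Pi_2$ into a bounded neighbourhood of $\Pi_1$.

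We show that almost surely no such $S$ exists. Fix an integer $t$, and consider the $t$-bi-Lipschitz affine maps with $|S(0)|\le t$. Condition on $\Pi_2$. For $R$ large, it has at least $cR^d$ points in the ball of radius $R$ that are pairwise more than $2t(t+1)$ apart.

For a fixed $S$, the balls of radius $t+1$ about the images of these points are disjoint. They all meet $\Pi_1$ with probability at most $e^{-c'R^d}$. Polynomially many maps in the class approximate all the others to within 1 on the ball of radius $R$. A union bound, with $R\to\infty$, shows that almost surely no map in the class sends $\Pi_2$ into the $t$-neighbourhood of $\Pi_1$. Taking the union over $t$ completes the proof. ∎
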